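# Rational approximation of power functions on a compact subset of the real line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Stahl's asymptotic formulas for the best rational approximation of $|x|$ and $x^\beta$ from an interval to an arbitrary compact subset of the real line and of the half-line, respectively. The limit always exists and is expressed through harmonic measure. It is positive exactly when the Green function has the best possible smoothness at the singular point.

## 1. Introduction and the main results

For a compact set $E\subset\mathbb R$ and a continuous function $f$ on $E$, put
$$R_n(f,E):=\inf_r\ \sup_{x\in E}|f(x)-r(x)|,$$
where $r$ runs over the real rational functions of degree at most $n$ without poles on $E$. Poles in the gaps of $E$ are allowed.

Newman [10] discovered that $R_n(|x|,[-1,1])$ decays exponentially in $\sqrt n$. Vyacheslavov [18] found its exact order, and Ganelius [6] studied $x^\beta$. Stahl [13, 14] then proved that
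$$\lim_{n\to\infty}e^{\pi\sqrt n}R_n(|x|,[-1,1])=8,\qquad \lim_{n\to\infty}e^{2\pi\sqrt{\beta n}}R_n(x^\beta,[0,1])=4^{1+\beta}|\sin\pi\beta|. \tag{1.1}$$
The first formula had been conjectured by Varga, Ruttan and Carpenter [16].

For polynomials, the passage from an interval to a general set has been studied in detail. Vasiliev [17] and Totik [15, Chapter 10] extended Bernstein's limit to interior points of a compact set, and Andrievskii [1, 2] described the sets on which Bernstein's order of approximation persists. We solve the corresponding problems for (1.1): whether the limits exist on a general compact set, what they are, and when they are positive. We know of no earlier answer, even for two intervals.

We use standard potential theory [9, 11]. Let $E$ be non-polar and $x_0\in E$. Let $u$ be the solution of the Dirichlet problem in $\overline{\mathbb C}\setminus E$ with boundary values $\operatorname{sgn}(x-x_0)$, extended to $E$ by these values. Define $\varrho=\varrho(E,x_0)\in[0,\infty)$ by
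$$\log 2\varrho:=\int_0^\infty\left(\frac{u(x_0+x)-u(x_0-x)}2-\mathbf 1_{(0,1)}(x)\right)\frac{dx}x . \tag{1.2}$$
The expression in brackets is nonpositive on $(0,1)$ and is $O(1/x)$ at infinity, so the integral is finite or $-\infty$. For polar $E$ we put $\varrho:=0$.

**Theorem 1.** *Let $E\subset\mathbb R$ be compact, $x_0\in E$, and let $\alpha$ be an odd positive integer. Then*
$$\lim_{n\to\infty}e^{\pi\sqrt{\alpha n}}R_n(|x-x_0|^\alpha,E)=4\,\bigl(2\varrho(E,x_0)\bigr)^\alpha .$$
*In particular, $e^{\pi\sqrt n}R_n(|x-x_0|,E)\to8\varrho(E,x_0)$.*

**Theorem 2.** *Let $F\subset[0,\infty)$ be compact, $0\in F$, and let $E:=\{x\in\mathbb R:x^2\in F\}$. Then for every non-integer $\beta>0$,*
$$\lim_{n\to\infty}e^{2\pi\sqrt{\beta n}}R_n(x^\beta,F)=4^{1+\beta}|\sin\pi\beta|\,\varrho(E,0)^{2\beta}.$$

For $E=[-1,1]$ and $x_0=0$ we have $u(x)=\frac2\pi\arcsin\frac1x$ for $|x|>1$, so $\varrho=1$. Thus we recover (1.1), which is not used in the proofs. The function $|x-x_0|^\alpha$ with non-integer $\alpha$, on a set lying on both sides of $x_0$, is not covered by these theorems.

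Let $g_E$ be the Green function of $\overline{\mathbb C}\setminus E$ with pole at infinity.

**Theorem 3.** *Let $E\subset\mathbb R$ be compact and non-polar, and let $x_0\in E$. Then $\varrho(E,x_0)>0$ if and only if*
$$\sup_{z\in\mathbb C\setminus E}\frac{g_E(z)}{|z-x_0|}<\infty . \tag{1.3}$$

In Theorem 2 we have $2g_E(z)=g_F(z^2)$, so the limit there is positive exactly when $g_F(z)=O(|z|^{1/2})$. Geometric descriptions of these conditions can be found in [4, 5, 15].

By [2, Theorem 2], for $\alpha>0$ not an even integer, (1.3) holds if and only if the error of best approximation of $|x-x_0|^\alpha$ on $E$ by polynomials of degree $n$ is bounded below by $cn^{-\alpha}$ with some $c>0$. This gives the following consequence.

**Corollary.** *The rational approximation of $|x-x_0|$ on $E$ has exact order $e^{-\pi\sqrt n}$ if and only if its polynomial approximation has exact order $1/n$.*

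Several ingredients of the proofs are classical. Products with zeros clustering at the singularity go back to Newman [10], and the use of condensers to Gonchar [7]. The Green function of $[-1,1]$ is used to gain a factor $2$ in the lower bounds, as in [12, 13, 14]. Formula (2.10) is the error formula for multipoint Padé approximants of a Markov function [8]. Theorem 3 is proved by the method of Benedicks [3], whose criterion was related to (1.3) in [5].

## 2. Auxiliary results

Since $\varrho(cE,0)=c\varrho(E,0)$ for $c>0$, we assume from now on that $x_0=0$ and $E\subset[-1,1]$. In this section $E$ is non-polar. Put
$$u_0(z):=1-\tfrac2\pi|\arg z|,\qquad d(x):=1-u(x)\operatorname{sgn}x\ge0\quad(x\in\mathbb R).$$
In $\mathbb C\setminus\{0\}$, the distribution $\Delta u_0$ is the measure $-\frac4\pi\frac{dx}x$ on $\mathbb R$. By (1.2),
$$\varrho>0\iff\int_{-1}^1\frac{d(x)}{|x|}\,dx<\infty. \tag{2.1}$$

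After a change on a polar set, $u$ is superharmonic near $(0,\infty)$ and subharmonic near $(-\infty,0)$, and $|u|\le1$. Hence $-\Delta u=2\pi\nu$ in $\overline{\mathbb C}\setminus\{0\}$, where $\nu$ is carried by $E$ and $d\nu=\operatorname{sgn}x\,d|\nu|$. Since $u$ is bounded, it belongs locally to $W^{1,2}$ there, and $\nu$ vanishes on polar sets. In particular, $u=\operatorname{sgn}x$ holds $|\nu|$-a.e. Testing $\Delta u$ against cutoff functions gives
$$|\nu|(\{t\le|x|\le2t\})\le C,\qquad t>0. \tag{2.2}$$

**Lemma 1.** *If $Z$ is a rational function with $Z(0)=1$, then*
$$-\int\log|Z|\,d\nu\le2\deg Z .$$

**Proof.** The function $u(\zeta)+\int\log|1-x/\zeta|\,d\nu(x)$ is harmonic in $\overline{\mathbb C}\setminus\{0\}$. By (2.2), the mean of its modulus over $|\zeta|=t$ is $O(\log^2t)$ as $t\to0$. It is therefore constant, and equal to $u(\infty)$. Factoring $Z$, we see that $-\int\log|Z|\,d\nu$ is the sum of the values of $u$ at the zeros of $Z$ in $\overline{\mathbb C}$ minus the sum of its values at the poles. It remains to use $|u|\le1$. $\square$

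Fix $\alpha>0$ and suppose that $\varrho>0$. For a parameter $T\to\infty$ we write
$$\tau:=e^{-T},\qquad K:=T^{1/4},\qquad h(z):=\log^+\frac{|z|}\tau,\qquad N:=\frac{\alpha}{\pi^2}(T+\log2\varrho)^2 .$$
The positive constants $c,C$ and all implied constants may depend on $E$ and $\alpha$.

**Lemma 2.** *If $\varrho>0$, then*
$$\alpha\int h\,d|\nu|=2N+o(T), \tag{2.3}$$
*and the radial derivative of $u$ belongs to $L^2(\mathbb C)$.*

**Proof.** Apply Green's formula to $u$ and $hu_0$ in a large disc. The gradients of $h$ and $u_0$ are orthogonal, $\Delta h$ is a measure of mass $2\pi$, and $\nabla u=O(|z|^{-2})$ at infinity. Therefore
$$2\pi\int h\,d|\nu|=\frac4\pi\int_\tau^\infty\log\frac x\tau\,\bigl(u(x)-u(-x)\bigr)\frac{dx}x+O(1).$$
By (1.2) and dominated convergence, the last integral is $T^2+2T\log2\varrho+o(T)$. This proves (2.3).

The bounded function $w:=u_0-u$ vanishes $|\nu|$-a.e. Hence
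$$\Delta(w^2)=2|\nabla w|^2-\frac8\pi\,\frac{d(x)}{|x|}\,dx\qquad\text{in }\mathbb C\setminus\{0\}.$$
Test this identity against a nonnegative radial cutoff which equals $1$ for $t\le|z|\le2$, vanishes outside $t/2\le|z|\le4$, and has Laplacian bounded in $L^1$ independently of $t$. Letting $t\to0$ and using (2.1), we find that $\nabla w\in L^2(\{|z|<2\})$. The radial derivative of $u_0$ is zero, and $\nabla u=O(|z|^{-2})$, so the second assertion follows. $\square$

**Lemma 3.** *Let $E$ be a finite union of nondegenerate intervals with $0$ in its interior. For large $T$ there is a real rational function $Z$ of degree $N+o(T)$, with positive zeros, negative poles and $Z(0)=1$, which has the following properties.*

(i) *$Z$ has no zeros or poles in $(-\tau e^{-K},\tau e^{-K})$.*

(ii) *Uniformly for $x\in E$ with $|x|\ge\tau e^{-K}$,*
$$|Z(x)|^{\operatorname{sgn}x}=o(1)\qquad\text{and}\qquad|Z(x)|^{\operatorname{sgn}x}\le(2+o(1))\,(\tau/|x|)^\alpha .$$

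(iii) *Every interval $[t,te^{C/K}]\subset[\tau e^{-K},e^K]$ contains a zero of $Z$.*

(iv) *If $E=-E$, then $Z(-z)=1/Z(z)$.*

**Proof.** *Step 1: splitting $\nu$.* The restriction of $u-u_0$ to the upper half-plane continues harmonically across a neighborhood of $0$. So $\nu$ has density $2/(\pi^2x)+O(1)$ near $0$. Put $\chi(t):=(1-t/\delta)_+$, with $\delta\in(0,1)$ fixed and so small that
$$d\nu_1:=d\nu-\frac2{\pi^2}\,\chi(|x|)\frac{dx}x$$
is nonnegative on $(0,\infty)$ and nonpositive on $(-\infty,0)$. The density of $\nu_1$ has at most inverse square root singularities, so $|\nu_1|(I)\le C|I|^{1/2}$ for every interval $I$. Let
$$V_0(z):=\frac2{\pi^2}\int_0^\infty\log\left|\frac{t+z}{t-z}\right|\chi(t)\frac{dt}t,\qquad V_1(z):=-\int\log\left|1-\frac zt\right|d\nu_1(t).$$
With $\chi$ replaced by $1$, the first formula gives $u_0$. Hence $u-V_0-V_1$ tends to $0$ at the origin. It is also harmonic in $\mathbb C\setminus\{0\}$ and of at most logarithmic growth, so
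$$u=V_0+V_1. \tag{2.4}$$
Since $u$ and $V_0$ are bounded, $\nu_1(\mathbb R)=0$.

*Step 2: discretizing $\nu_1$.* Choose $t_j>0$ with $\alpha T\nu_1((0,t_j])=j$, for all possible $j\in\mathbb N$, and put $P_+(z):=\prod(1-z/t_j)$. Define $P_-$ in the same way from $|\nu_1|$ on $(-\infty,0)$. The two polynomials have the same degree, which is $O(T)$.

We have $t_j\ge b:=cT^{-2}$. For $x\in[-1,1]$, the function $t\mapsto\log\max(|t-x|,b)$ has sup-norm and variation $O(\log T)$ on $[0,1]$. Its integral against $\alpha T\nu_1$ over $(0,1]$ differs from that of $\log|t-x|$ by $O(1)$. Summation by parts gives
$$\sum_j\log|t_j-x|\le\alpha T\int_{(0,1]}\log|t-x|\,d\nu_1(t)+O(\log T),$$
with equality up to $O(\log T)$ when $x\le0$. Using this at $x$ and at $0$, together with its analogue for $P_-$, we get
$$-\log|P_+(x)/P_-(x)|\ge\alpha TV_1(x)-O(\log T),\qquad0<x\le1. \tag{2.5}$$
The bound $t_j\ge b$ also shows that
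$$P_+(x)/P_-(x)=1+o(1),\qquad|x|\le T^{-4}. \tag{2.6}$$

*Step 3: the main factor.* Define a nondecreasing function $\mu$ on $\mathbb R$ by $\mu(0)=0$ and
$$\mu'(s)=\frac{2\alpha}{\pi^2}\,s_+\,\chi(\tau e^s).$$
Let $\mu(s_j)=j-\frac12$, for all possible $j\in\mathbb N$, and put
$$B_0(z):=\prod_j\frac{\tau e^{s_j}-z}{\tau e^{s_j}+z}.$$
The kernel $k(s):=\log\coth(|s|/2)$ is even and has integral $\pi^2/2$. For $x=\tau e^\sigma$,
$$-\log|B_0(x)|=\sum_jk(s_j-\sigma)=I+D,$$
where, with $\psi(y):=\lfloor y+\frac12\rfloor-y$,
$$I:=\int k(s-\sigma)\mu'(s)\,ds,\qquad D:=\int k(s-\sigma)\,d\psi(\mu(s)).$$
From $s_+\ge s$ and $1-\chi(t)\le Ct^{1/2}$ we obtain the first of the following bounds. The second follows from $s_+=T-\min(T,\log\frac1t)$, where $t=\tau e^s$:
$$I\ge\alpha\sigma-o(1)\quad(x\le T^{-4}),\qquad I\ge\alpha TV_0(x)-O(\log T)\quad(T^{-4}\le x\le1). \tag{2.7}$$
Replacing $k$ by $\min(k,k(T^{-2}))$ decreases the sum and changes $I$ by $o(1)$. The truncated kernel has variation $O(\log T)$, so
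$$D\ge-O(\log T),\qquad x>0. \tag{2.8}$$

We claim the sharper bound
$$D\ge-\log2-o(1),\qquad\tau e^K\le x\le T^{-4}. \tag{2.9}$$
In this range $m:=\mu'(\sigma)\to\infty$. Fix a large integer $Y$. For $|s-\sigma|\le Y$ we have $\mu''(s)=O(1)$. Write $k=k_1+k_2$ with $k_2:=\min(k,k(Y/m))$.

The contribution of $k_2$ to $D$ is $-\int k_2'(s-\sigma)\psi(\mu(s))\,ds$. The part with $|s-\sigma|>Y$ is at most $k(Y)$ in modulus. Since $\psi$ is periodic with mean zero, the integral of $\psi(\mu(s))$ over any subinterval of $[\sigma-Y,\sigma+Y]$ is $O(1/m)$. Also $|k'(Y/m)|\le m/Y$. By the second mean value theorem, the remaining part is $O(1/Y)$.

Along a subsequence of any given sequence of $T$ and $x$, the points $m(s_j-\sigma)$ converge locally to a lattice $\mathbb Z+\theta$, $0\le\theta<1$. The lower limit of the contribution of $k_1$ is then at least
$$\sum_{j\in\mathbb Z}\log^+\frac Y{|j+\theta|}-2Y=\log\frac{\pi\,Y^{2Y}e^{-2Y}}{\Gamma(Y+\theta)\,\Gamma(Y+1-\theta)\,\sin\pi\theta}.$$
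By Stirling's formula this is at least $-\log2-O(1/Y)$. Letting $Y\to\infty$ proves (2.9).

*Step 4: the two end zones.* Let $B_1(z):=\prod(a-z)/(a+z)$, where $a$ runs over the points $e^{j/K}$, $j\in\mathbb Z$, that lie in
$$J:=[\tau e^{-K},\tau e^K]\cup[T^{-4},e^K].$$
Then $\deg B_1=O(K^2)=o(T)$. Moreover $|B_1|\le1$ on $(0,\infty)$ and $|B_1|\le e^{-cK}$ on $J$. Put
$$Z:=B_0B_1P_+/P_-.$$
Properties (i), (iii) and (iv) follow from the construction. By (2.3),
$$2\deg Z=2\mu(\infty)+\alpha T|\nu_1|(\mathbb R)+o(T)=\alpha\int h\,d|\nu|+o(T)=2N+o(T).$$

For $\tau e^K\le x\le T^{-4}$, property (ii) follows from (2.6), (2.7) and (2.9). For $x\in E\cap J$ it follows from (2.4)–(2.8) and $|B_0(x)|\le1$, because $u(x)=1$ and $K/\log T\to\infty$. Negative $x$ are treated in the same way. $\square$

Call a point $\xi>0$ *$\delta$-surrounded* by a set of nodes if every interval $[t,(1+\delta)t]\subset[\delta\xi,\xi/\delta]$ contains a node.

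**Lemma 4.** *Let $0<\gamma<1$ and $\eta>0$. There is $\delta>0$ with the following property. For any positive nodes $a_1,\dots,a_{2m}$ there is a function*
$$r(x)=\sum_{j=1}^m\frac{c_jx}{x+t_j},\qquad c_j,t_j>0,$$
*depending only on $\gamma$ and the nodes, such that for every $\delta$-surrounded $\xi$,*
$$|\xi^{2\gamma}-r(\xi^2)|\le(2+\eta)\sin(\pi\gamma)\,\xi^{2\gamma}|B(\xi)|,\qquad B(z):=\prod_j\frac{a_j-z}{a_j+z}.$$

**Proof.** Put $d\sigma:=\frac{\sin\pi\gamma}\pi t^{\gamma-1}dt$ on $(0,\infty)$, so that $x^{\gamma-1}=\int(x+t)^{-1}d\sigma(t)$. Let $\Omega(t):=\prod(a_j^2+t)$. The measure $d\sigma/\Omega$ has finite moments up to order $2m-1$. Let $t_j$ and $w_j$ be the nodes and weights of its $m$-point Gauss quadrature, let $q(t):=\prod(t-t_j)$, and put $c_j:=w_j\Omega(t_j)$.

The quadrature is exact for $\bigl(\Omega(t)-\Omega(-x)q(t)^2/q(-x)^2\bigr)/(x+t)$, which is a polynomial in $t$ of degree at most $2m-1$. Hence
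$$x^\gamma-r(x)=x\,\Omega(-x)\int\frac{q(t)^2}{q(-x)^2}\,\frac{d\sigma(t)}{(x+t)\Omega(t)}. \tag{2.10}$$
The integral does not decrease if $q$ is replaced by a real polynomial $P$ of degree at most $m$ with $P(-x)\ne0$. Indeed, $P(t)/P(-x)-q(t)/q(-x)$ equals $x+t$ times a polynomial of degree less than $m$, and $q$ is orthogonal to all such polynomials.

By scaling we may take $\xi=1$. Let $A(z):=\prod(a_j+z)$. Let $\Phi$ be a real rational function, bounded at infinity, with simple poles among the points $-a_j$. Define $P$ by
$$P(-z^2):=A(z)\Phi(z)+A(-z)\Phi(-z).$$
Since $\Omega(y^2)=|A(iy)|^2$, formula (2.10) yields
$$|1-r(1)|\le\frac{2\sin\pi\gamma}\pi\,\frac{|B(1)|}{(\Phi(1)+B(1)\Phi(-1))^2}\int_0^\infty|\Phi(iy)+B(iy)\Phi(-iy)|^2\,\frac{y^{2\gamma-1}dy}{1+y^2}. \tag{2.11}$$

Put $p:=\frac12-\gamma$. If $z^p$ is substituted for $\Phi$, the last integral becomes
$$\int_0^\infty\frac{2+2\operatorname{Re}\bigl(e^{-i\pi p}B(iy)\bigr)}{1+y^2}\,dy .$$
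As $\delta\to0$, the Blaschke product $B$ tends to $0$ locally uniformly in the right half-plane. It therefore tends to $0$ weak-star on the imaginary axis, and this integral tends to $\pi$.

It remains to approximate $z^p$. For $p<0$ it is a constant multiple of $\int_0^\infty b^p(z+b)^{-1}db$, and for $p>0$ of $\int_0^\infty zb^{p-1}(z+b)^{-1}db$. Truncations of these integrals are $O(y^p)$ at $z=iy$. Passing to Riemann sums, we obtain a fixed rational function, bounded at infinity and with simple poles in $(-\infty,0)\setminus\{-1\}$, which is as close to $z^p$ as we wish, both at $z=1$ and in the weighted $L^2$ norm of (2.11). For $p=0$ we take the constant $1$.

Move each pole of this function to the nearest point $-a_j$. This produces an admissible $\Phi$ and changes the function by $o(1)$ as $\delta\to0$, on the imaginary axis and at $\pm1$. Now (2.11) gives the lemma. $\square$

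## 3. Proof of Theorem 1

*Upper bound.* First let $E$ be as in Lemma 3, and put
$$r(x):=x^\alpha\frac{1-Z(x)}{1+Z(x)}.$$
Then $\deg r\le N+o(T)$. Since $\alpha$ is odd,
$$|x|^\alpha-r(x)=2|x|^\alpha\frac{Z(x)^{\operatorname{sgn}x}}{1+Z(x)^{\operatorname{sgn}x}}.$$
For $|x|<\tau e^{-K}$ we have $Z(x)>0$, so this error is $o(\tau^\alpha)$. On the rest of $E$ it is at most $(4+o(1))\tau^\alpha$ in modulus, by (ii).

Given $\eta>0$, take $T=\pi\sqrt{n/\alpha}-\log2\varrho-\eta$. Then $\deg r\le n$ for large $n$. Letting $\eta\to0$, we obtain
$$\limsup_{n\to\infty}e^{\pi\sqrt{\alpha n}}R_n(|x|^\alpha,E)\le4(2\varrho)^\alpha. \tag{3.1}$$

A general non-polar $E$ is approximated by finite unions of intervals, as in [2]. We may assume that $E\subset[-\frac12,\frac12]$. Put
$$E_j:=\{x\in\mathbb R:\operatorname{dist}(x,E)\le1/j\},\qquad j\ge2.$$
The harmonic measures of $\overline{\mathbb C}\setminus E_j$ converge weakly to that of $\overline{\mathbb C}\setminus E$, which has no atom at $0$. So the corresponding functions $u_j$ converge to $u$ a.e. on $\mathbb R$. Apply Fatou's lemma on $(0,1)$ and dominated convergence on $(1,\infty)$ in (1.2). This gives
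$$\limsup_{j\to\infty}\varrho(E_j,0)\le\varrho(E,0). \tag{3.2}$$
Since $R_n$ increases with the set, (3.1) follows for $E$.

If $E$ is polar, add to it a symmetric pair of intervals not containing $0$. For the enlarged set, $u$ extends harmonically to a neighborhood of $0$, so its $\varrho$ is zero. Thus (3.1) holds in this case too.

*Lower bound.* We may assume that $\varrho>0$. Let $G$ be the Green function of $\overline{\mathbb C}\setminus[-1,1]$ with pole at infinity, extended by zero to $[-1,1]$, and let $\lambda$ be the arcsine distribution. Then
$$G(w)=\log2+\int\log|w-y|\,d\lambda(y),\qquad G(w)=\log|2w|+O(|w|^{-2})\quad(w\to\infty). \tag{3.3}$$

Suppose that $\deg r\le n$ and that $\bigl||x|^\alpha-r(x)\bigr|\le\varepsilon:=4\tau^\alpha$ on $E$. For $y\ne-r(0)/\varepsilon$, apply Lemma 1 to
$$Z_y(x):=\frac{x^\alpha-r(x)-\varepsilon y}{-x^\alpha-r(x)-\varepsilon y}.$$
With $a(x):=(|x|^\alpha-r(x))/\varepsilon$ and $b(x):=a(x)-2|x|^\alpha/\varepsilon$, the result reads
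$$\int\log\left|\frac{b(x)-y}{a(x)-y}\right|d|\nu|(x)\le2(n+\alpha).$$

We integrate this inequality against $\lambda$. The integrand is bounded in modulus by
$$3|a-b|^{1/3}\bigl(|a-y|^{-1/3}+|b-y|^{-1/3}\bigr),$$
so Fubini's theorem applies by (2.2). Since $a(x)\in[-1,1]$ on $E$, we get
$$\int G(b(x))\,d|\nu|(x)\le2(n+\alpha).$$
Here $G\ge0$ and $|2b(x)|\ge(|x|/\tau)^\alpha-2$. Hence $G(b(x))\ge\alpha h(x)-C(\tau/|x|)^\alpha$ for $x\in E$ with $|x|>\tau$. By (2.2) and (2.3),
$$n\ge N-o(T). \tag{3.4}$$

For fixed $\eta>0$ and $T=\pi\sqrt{n/\alpha}-\log2\varrho+\eta$, inequality (3.4) fails when $n$ is large. So $R_n(|x|^\alpha,E)\ge4e^{-\alpha T}$ for such $n$. Letting $\eta\to0$ completes the proof. $\square$

## 4. Proof of Theorem 2

Put $\alpha:=2\beta$ and $S:=|\sin\pi\beta|$. The set $E$ is now symmetric.

*Upper bound.* By (3.2) and the remark on polar sets that follows it, we may assume that $E$ is as in Lemma 3. Apply Lemma 4 with $\gamma=\beta-\lfloor\beta\rfloor$, taking the zeros of $Z$ as nodes and adding one node if their number is odd. By (iv), $|B|\le|Z|$ on $(0,\infty)$. Multiply the resulting approximant by $x^{\lfloor\beta\rfloor}$. We obtain a rational function $r$ of degree at most $N/2+o(T)$, which is nonnegative and increasing on $[0,\infty)$.

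Let $\xi_0:=\tau e^{-K/2}$. By (iii), for each fixed $\delta$ all points of $[\xi_0,1]$ are $\delta$-surrounded when $T$ is large. Hence, by (ii),
$$|\xi^\alpha-r(\xi^2)|\le(4+o(1))S\tau^\alpha,\qquad\xi\in E,\ \xi\ge\xi_0 .$$
Lemma 4 also gives $r(\xi_0^2)=O(\xi_0^\alpha)$. By monotonicity, the error on $[0,\xi_0]$ is $o(\tau^\alpha)$. Taking $T=\pi\sqrt{2n/\alpha}-\log2\varrho-\eta$ and letting $\eta\to0$, we find that
$$\limsup_{n\to\infty}e^{2\pi\sqrt{\beta n}}R_n(x^\beta,F)\le4S(2\varrho)^{2\beta}.$$

*Lower bound.* Assume that $\varrho>0$. Let $r=p/q$, where $p$ and $q$ are coprime real polynomials of degree at most $n$, and suppose that $|x^\beta-r(x)|\le\varepsilon:=4S\tau^\alpha$ on $F$. As in Section 3, it suffices to prove that
$$2n\ge N-o(T). \tag{4.1}$$
If $\alpha$ is an odd integer, this is (3.4) for $r(z^2)$. So let $\alpha\notin\mathbb Z$. Then $\kappa:=e^{-i\pi\alpha}$ is not real, and $|1-\kappa|=2S$. We may also assume that $n\le T^3$.

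*Step 1: a test function.* Let $\tau_1:=\tau e^{K/\alpha}$. In the right half-plane $\Pi$ put
$$f(z):=\frac{r(z^2)}{z^\alpha},\qquad Q(z):=\frac{(z+\tau_1)^\alpha}\varepsilon,\qquad W:=Q\cdot(f-1),\qquad\Lambda:=\log|4SQ| .$$
The function $\Lambda$ is harmonic, and $\Lambda\ge\max(K,\alpha h)$. In the first quadrant define
$$U:=\Lambda+\log\frac{|f-\kappa|}{2S}-G(W),\qquad v:=\min\left(1,\frac{(U-1/K)_+}\Lambda\right).$$
Extend $U$ and $v$ to $\Pi$ symmetrically in the real axis. By (3.3), at points of the first quadrant where $|W|$ is large,
$$U=\Theta(f)+O(|W|^{-2}),\qquad\Theta(w):=\log\left|\frac{w-\kappa}{w-1}\right|. \tag{4.2}$$

On the positive imaginary axis, $f$ takes values in $e^{-i\pi\beta}\mathbb R\cup\{\infty\}$. This line has distance $S$ from $1$, and $\Theta$ vanishes on it. Moreover, $f$ tends to $0$ or $\infty$ as $z\to0$ and as $z\to\infty$. Hence, for large $T$, the function $v$ is continuous, belongs to $W^{1,2}$, and has compact support in $\Pi$. It vanishes near the poles of $f$, and near the zeros of $f-\kappa$ in the first quadrant.

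Where $0<v<1$ we have $U=\Lambda v+1/K$. Also $\int_\Pi\nabla(v^2)\cdot\nabla\Lambda=0$. Green's formula and the Cauchy–Riemann equations therefore give
$$\int_\Pi\Lambda|\nabla v|^2=\int_\Pi\nabla v\cdot\nabla U=\int_\Pi v\,\Delta(G\circ W)+2\int_0^\infty v\,d\vartheta. \tag{4.3}$$
Here $\vartheta$ is a continuous branch on $(0,\infty)$ of $\arg(f-\kappa)$ modulo $\pi$. It is smooth across the poles of $f$.

*Step 2: counting zeros.* Let $\ell$ be the number of distinct positive zeros of $q$. Apply the argument principle to $p(x)-x^\beta q(x)$ on a keyhole contour around $(-\infty,0]$.

The large circle contributes at most $2\pi(n+\beta)+o(1)$, and the small circle at most $o(1)$. On each side of the cut the function does not vanish, and its imaginary part vanishes only at the negative zeros of $q$. So each side contributes at most $\pi(n-\ell+1)$. Thus $f=1$ has at most $2n-\ell+\beta+1$ solutions in $\Pi$.

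On the corresponding contour in the $z$-plane, $|f-1|\ge S/2>1/|Q|$. By Rouché's theorem, the same bound holds for the equation $W=y$ whenever $y\in[-1,1]$. By (3.3),
$$\int_\Pi v\,\Delta(G\circ W)\le2\pi(2n-\ell+\beta+1). \tag{4.4}$$

*Step 3: the boundary term.* The map $w\mapsto\arg(w-\kappa)$ is a diffeomorphism of $\mathbb R\cup\{\infty\}$ onto $\mathbb R/\pi\mathbb Z$. On $(0,\infty)$ we may therefore regard $\Theta(f)$ as a $\pi$-periodic function of $\vartheta$, with one logarithmic singularity per period. Put
$$\Psi(\vartheta):=\min\bigl(K/2,(\Theta-1/K)_+\bigr).$$
The integral of $\Psi$ over a period is bounded independently of $K$.

If $\Theta\le K/2$, then $|W|\ge ce^{K/2}$, and (4.2) gives $v=\Psi/\Lambda+O(e^{-K})$. The values of $\vartheta$ with $\Theta>K/2$ have measure $O(e^{-K/2})$ per period, and for them $|v-\Psi/\Lambda|\le1$. By Descartes' rule of signs, $f$ takes each nonzero real value at most $2n+1$ times on $(0,\infty)$. Hence
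$$\int_0^\infty v\,d\vartheta=\int_0^\infty\frac{\Psi(\vartheta)}\Lambda\,d\vartheta+O(ne^{-K/2}).$$

Since $f$ has $\ell$ positive poles, the range of $\vartheta$ has length at most $\pi(\ell+1)$. On $(0,\infty)$ the function $1/\Lambda$ is decreasing and at most $1/K$. By the second mean value theorem, the integral on the right is $O((\ell+1)/K)$. For large $T$, its dependence on $\ell$ is absorbed by the term $-2\pi\ell$ in (4.4). So (4.3) gives
$$\alpha\int_\Pi h|\nabla v|^2\le4\pi n+O(1). \tag{4.5}$$

*Step 4: comparison with $u$.* Let $x\in E$ and $x\ge\tau_1$. Then $|f(x)-1|\le4Se^{-K}$ and $|W(x)|\le(1+\tau_1/x)^\alpha$. Consequently
$$\alpha h(x)(1-v(x))\le\Lambda(x)(1-v(x))\le2/K+C(\tau_1/x)^{1/2}.$$
For $\tau<x<\tau_1$ we have $\alpha h(x)\le K$. By (2.2),
$$\int_{(0,\infty)}h\,(1-v)\,d\nu=O(T/K+K^2)=o(T). \tag{4.6}$$

Extend $v$ to $\mathbb C$ as an odd function, noting that $u$ is odd as well. Since $|\nabla v|^2\ge\nabla(2v-u)\cdot\nabla u$, integration by parts gives
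$$\int_{\mathbb C}h|\nabla v|^2\ge2\pi\int h\,(2v-u)\,d\nu-\int_{\mathbb C}(2v-u)\,\nabla h\cdot\nabla u .$$
The last integral involves only the radial derivative of $u$. By Lemma 2, the Cauchy–Schwarz inequality on $\tau<|z|<2$, and the decay of $\nabla u$ at infinity, it is $O(\sqrt T)$. Using (4.6) and (2.3), we obtain
$$2\alpha\int_\Pi h|\nabla v|^2\ge2\pi\alpha\int h\,d|\nu|-o(T)=4\pi N-o(T).$$
Together with (4.5), this proves (4.1). $\square$

## 5. Proof of Theorem 3

Write $g:=g_E$. Up to an additive constant, $g(z)=\int\log|z-t|\,d\mu_E(t)$, where $\mu_E$ is the equilibrium measure of $E$. So $g$ increases with $|\operatorname{Im}z|$, and Harnack's inequality gives $g(z)\le Cg(i|z|)$. By the Poisson formula,
$$M(y):=\frac{g(iy)}y=\frac1\pi\int_{\mathbb R}\frac{g(x)\,dx}{x^2+y^2},\qquad y>0. \tag{5.1}$$
Thus $M$ is positive and decreasing. Condition (1.3) is equivalent to the boundedness of $M$, and also to $\int g(x)x^{-2}dx<\infty$.

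For real $x\notin E$, let $b(x)$ be the harmonic measure at $x$ of the circle $\Gamma_x:=\{|z-x|=|x|/2\}$, relative to the disc bounded by $\Gamma_x$ with $E$ removed. Put $b:=0$ on $E$. We show that both (1.3) and $\varrho>0$ are equivalent to Benedicks' condition
$$\int_{-1}^1\frac{b(x)}{|x|}\,dx<\infty. \tag{5.2}$$

The harmonic function $-\operatorname{Re}(z-x)^2$ vanishes at $x$ and is nonpositive on $\mathbb R$. Its integral over $\Gamma_x$ against harmonic measure is therefore nonnegative. It follows that the part of $\Gamma_x$ where $|\operatorname{Im}z|\ge|x|/4$ has harmonic measure at least $b(x)/3$. By Harnack's inequality and the maximum principle, for almost all real $x$,
$$c\,b(x)\,g(i|x|)\le g(x)\le C\,b(x)\,g(i|x|), \tag{5.3}$$
$$c\,b(x)\bigl(1-|u(i|x|)|\bigr)\le d(x)\le2b(x). \tag{5.4}$$

Since $g(i|x|)\ge M(1)|x|$ for $|x|\le1$, the left side of (5.3) shows that (1.3) implies (5.2).

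Conversely, assume (5.2). We have $g(i|x|)\le M(y)\max(|x|,y)$ for all $x$ and $y>0$. By (5.1) and (5.3), for $0<\delta<1$,
$$M(y)\le C_\delta+CM(y)\int_{-\delta}^\delta\frac{b(x)}{|x|}\,dx,$$
where $C$ does not depend on $\delta$. Taking $\delta$ small, we see that $M$ is bounded, which is (1.3).

By (2.1) and the right side of (5.4), condition (5.2) implies $\varrho>0$. Finally, let $\varrho>0$. By the Poisson formula, (2.1) and dominated convergence,
$$|u(iy)|\le\frac1\pi\int_{\mathbb R}\frac{y\,d(x)}{x^2+y^2}\,dx\to0,\qquad y\to0 .$$
The left side of (5.4) and (2.1) now give (5.2). $\square$
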